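\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{note}{Note}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\d{{\rm d}}
\def\w{\wedge}
\def\eps{\varepsilon}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\cS{{\mathcal S}}
\def\cY{{\mathcal Y}}
\def\cL{{\mathcal L}}
\def\cB{{\mathcal B}}
\def\cK{{\mathcal K}}
\def\hook{\mathbin{\lrcorner}}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\GG{G}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\SU{SU}

\begin{document}

\title{Hyperbolic Lagrangian Submanifolds of the 6-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
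\maketitle

\begin{center}{\large\bf Abstract}\end{center}

\noindent We prove that infinitely many closed hyperbolic 3-manifolds admit Lagrangian immersions in the nearly K\"ahler 6-sphere $\cS^6$. Equivalently, they are the immersed links of coassociative cones in $\R^7$. These Lagrangians cannot be fibred by circles and have no continuous symmetries. We obtain them from a totally geodesic 3-sphere by attaching many others along a link of great circles, which covers a two-bridge knot, and then smoothing along the link.

\section{Introduction}\label{s1}

The $\GG_2$ structure on $\R^7$ induces a nondegenerate, non-closed 2-form $\omega$ on the unit sphere $\cS^6$. An immersion of a 3-manifold in $\cS^6$ is \emph{Lagrangian} if it pulls $\omega$ back to zero. Such an immersion is minimal, and the cone over it is \emph{coassociative}. Compact Lagrangians in $\cS^6$ therefore provide the conical models for singularities of coassociative 4-folds, and it is a basic problem to decide which 3-manifolds can arise.

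\subsection{Motivation}

The homogeneous Lagrangians in $\cS^6$ were found by Mashimo \cite{Mashimo}. Hopf lifts of plane curves and tubes about pseudoholomorphic curves give larger families \cite{DDVV,DV,Fox}. Lotay \cite{Lotay} classified the Lagrangians which are fibred by circles of constant radius, and observed that this class contained every example then known. To our knowledge, each compact example in the literature still comes from a fibration by circles or from a continuous symmetry. A closed hyperbolic 3-manifold admits neither, so these methods cannot reach it.

For special Lagrangian cones in $\C^3$, links of higher genus were obtained by gluing in \cite{HK} and by integrable systems methods in \cite{HPO}. Gluing in $\cS^6$ meets two difficulties. First, infinitesimal Lagrangian deformations are eigenforms of curl with eigenvalue $3$ \cite{LS,LotayS}, so every deformation is paired with an obstruction. Second, the 3-form $\d\omega$ integrates to zero over any chain with boundary on a Lagrangian. The corresponding period of a Lawlor neck is non-zero, so the usual model for resolving a transverse intersection (see, for example, \cite{Bera}) is unsuitable.

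We instead resolve intersections along \emph{circles}. The necks are modelled on $\{zw=\eps E(s)\}$, where $s$ is arclength on the circle, and topologically they perform Dehn surgery. Smoothing along a circle was considered for special Lagrangians in \cite{Salur}. We borrow from Kapouleas' \emph{linearized doubling} of minimal surfaces \cite{Kap,KM} the idea of using many exponentially small necks, whose size is found by matching singular Jacobi fields. In our setting the shape $E(s)$ of the neck is an unknown function, and matching gives a nonlocal equation for it. The links we use were studied by Walsh \cite{Walsh}.

\subsection{Summary}

Let $q$ be odd and let $p$ be coprime to $q$. The images of the real great circle in the unit sphere of $\C^2$ under the powers of $\mathrm{diag}(e^{2\pi i/q},e^{2\pi ip/q})$ form a link with $q$ components. Let $M(p,q)$ be the result of $+1$ surgery on every component, with the orientation fixed in $\S$\ref{s2}.

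We call $(p,q)$ \emph{admissible} if there are no integers $n_1,n_2$ with
\[
n_2\equiv pn_1\pmod q\qquad\text{and}\qquad 0<|n_1n_2|\leq 2\sqrt q.
\]
For prime $q$ this excludes only $O(\sqrt q\log q)$ residues $p$.

\begin{thm}\label{thm1}
There exists $q_0$ such that the following hold for every admissible pair $(p,q)$ with $q\geq q_0$.
\begin{itemize}
\item[\emph{(a)}] $M(p,q)$ is a closed hyperbolic 3-manifold, whose hyperbolic volume tends to infinity with $q$. It is a rational homology sphere if $q$ is prime.
\item[\emph{(b)}] $M(p,q)$ admits a Lagrangian immersion in $\cS^6$. The volume of the immersion is $2\pi^2(q+1)+o(1)$ as $q\to\infty$.
\end{itemize}
In particular, infinitely many closed hyperbolic 3-manifolds are immersed links of coassociative cones in $\R^7$.
\end{thm}

\begin{cor}\label{cor1}
The Lagrangians in Theorem \ref{thm1} admit no fibration by circles and no non-zero Killing field. Moreover, every closed connected oriented 3-manifold is the image, under a map of degree one, of a compact immersed Lagrangian in $\cS^6$.
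\end{cor}

\begin{note}
`Hyperbolic' refers to the manifold and not to the induced metric. We do not claim that the immersions are embeddings: the spheres we attach meet one another, and we leave those intersections unresolved. Our argument does not give a value for $q_0$.
\end{note}

In $\S$\ref{s2} we describe the configuration of spheres and prove Theorem \ref{thm1}(a). In $\S$\ref{s3} we study Jacobi fields with poles along great circles. In $\S$\ref{s4} we solve the matching equation, which becomes a Sturm--Liouville problem as $q\to\infty$. We construct approximately Lagrangian immersions in $\S$\ref{s5}, and in $\S$\ref{s6} we prove a uniform estimate for their linearised operators. Finally, in $\S$\ref{s7}, we perturb to exact solutions.

\begin{note}
Throughout, $(p,q)$ is admissible and $q$ is large. We write $A\lesssim B$ if $A\leq cB$ for a constant $c$ independent of $p$, $q$ and the parameter $\ell$ introduced in $\S$\ref{s4}. The letter $N$ denotes an exponent with the same independence, which may change from line to line.
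\end{note}

\section{Great circle links in the nearly K\"ahler 6-sphere}\label{s2}

\subsection{Lagrangians and Jacobi fields}

Write $\R^7=\R\oplus\C^3$, with coordinates $(x,u,z,w)$ and radial coordinate $\rho$. Put $\omega_u=\frac i2\d u\w\d\bar u$, and similarly for $z$ and $w$. The $\GG_2$ 3-form is
\begin{equation}\label{phi}
\varphi_0=\d x\w(\omega_u+\omega_z+\omega_w)+\Re(\d u\w\d z\w\d w).
\end{equation}
It defines forms $\omega$ and $\Upsilon=\frac13\d\omega$ on $\cS^6$ by
\[
\varphi_0=\tfrac13\,\d(\rho^3\omega)=\rho^2\d\rho\w\omega+\rho^3\Upsilon .
\]
Thus an immersion is Lagrangian if and only if $\varphi_0$ vanishes on its cone; that is, the cone is coassociative. We recall from \cite{HL} that $\GG_2$ acts transitively on coassociative 4-planes, and that the stabilizer of such a plane acts on it faithfully as $\SO(4)$.

\begin{dfn}
Let $S$ and $S'$ be the unit spheres in the coassociative planes $P=\{x=w=0\}$ and $P'=\{x=z=0\}$. We orient them as boundaries of balls with complex coordinates $(u,z)$ and $(u,w)$. They meet in the great circle $C=\{u=e^{is}\}$. We write $s=\arg u$ and $\theta=\arg z$.
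\end{dfn}

Let $V$ be a normal field on $S$, extended to $P\setminus\{0\}$ to be homogeneous of degree one. Let $W(u,z)$ and $X(u,z)$ be its $w$- and $x$-components. Then $(V\hook\varphi_0)|_P=X(\omega_u+\omega_z)+\Re(W\d u\w\d z)$. We identify $V$ with the 1-form
\begin{equation}\label{oneform}
v=(V\hook\omega)|_S=-X\big(|u|^2\d s+|z|^2\d\theta\big)-\Re\big(W(u\,\d z-z\,\d u)\big).
\end{equation}
Since $(V\hook\varphi_0)|_P$ is self-dual,
\begin{equation}\label{star}
(V\hook\Upsilon)|_S=-*v .
\end{equation}
By transitivity, \eqref{star} holds on every suitably oriented tangent 3-plane on which $\omega$ and $\Upsilon$ vanish. The linearisation of the Lagrangian condition is therefore
\[
Dv=\d v-3*v=*(\curl-3)v,\qquad\text{where }\curl=*\d .
\]
We call $v$ a \emph{Jacobi field} if $Dv=0$. The pull-back of $\varphi_0$ to the graph of $V$ is
\begin{equation}\label{graph}
\tfrac13\,\d(\rho^3Dv)+\tfrac i2\,\d X\w\d W\w\d\bar W,
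\end{equation}
where
\begin{equation}\label{jacobi}
\tfrac13\,\d(\rho^3Dv)=\d X\w(\omega_u+\omega_z)+\Re(\d u\w\d z\w\d W).
\end{equation}
Notice that \eqref{graph} has no quadratic term.

We call a form on $S$ \emph{even} if it is invariant under the antipodal map. The Hodge Laplacian $\Delta$ has eigenvalues $0,8,24,\ldots$ on even functions and $4,16,36,\ldots$ on even coexact 1-forms. Hence $\curl-3$ is invertible on even distributional 1-forms, with
\begin{equation}\label{green}
(\curl-3)^{-1}=\big(\curl+3-\tfrac13\d\d^*\big)(\Delta-9)^{-1}.
\end{equation}
All of this applies to $S'$ as well, since $(u,z,w)\mapsto(u,-w,z)$ lies in $\SU(3)\subseteq\GG_2$.

\subsection{The links}

We use a second pair of complex coordinates on $P$:
\[
\zeta_1=\Re u+i\Re z,\qquad \zeta_2=\Im u+i\Im z .
\]
In these coordinates $C$ is the real circle $(\cos s,\sin s)$.

\begin{dfn}
Let $T\subseteq\SO(4)\subseteq\GG_2$ be the torus of maps $\zeta\mapsto(e^{i\alpha_1}\zeta_1,e^{i\alpha_2}\zeta_2)$. Let $\gamma\in T$ have angles $(2\pi/q,2\pi p/q)$ and put $C_j=\gamma^jC$ for $j\in\Z/q$. Let $\Gamma_0\subseteq\GG_2$ be generated by the maps $h_1,h_2,h_3$ which send $(x,u,z,w)$ to
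\[
(x,-u,-z,w),\qquad (x,u,-z,-w),\qquad(-x,\bar u,\bar z,\bar w)
\]
respectively. They send $\zeta$ to $-\zeta$, $\bar\zeta$ and $(\zeta_1,-\zeta_2)$, so $\Gamma=\langle\gamma\rangle\rtimes\Gamma_0$ is a subgroup of $\GG_2$ of order $8q$.
\end{dfn}

We shall smooth $S\cup\bigcup_j\gamma^jS'$ along the circles $C_j$, equivariantly under $\Gamma$. The group $\Gamma_0$ preserves $S$ and $S'$, and contains an element acting antipodally on each. Thus $\Gamma_0$-invariant forms on either sphere are even.

For $g\in T$ with angles $(\alpha_1,\alpha_2)$, let $m(g)=|\sin\alpha_1\sin\alpha_2|^{-1/2}$. The distance $d_g$ to the plane spanned by $gC$ is given by
\begin{equation}\label{dist}
d_g(\zeta)^2=\big(\Im e^{-i\alpha_1}\zeta_1\big)^2+\big(\Im e^{-i\alpha_2}\zeta_2\big)^2 .
\end{equation}
We write $d_j=d_{\gamma^j}$. By \eqref{dist}, the circles $C_j$ are at distance at least $2/q$ from one another.

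\begin{lemma}\label{lattice}
\begin{itemize}
\item[\emph{(a)}] $\|d_g^{-1}\|_{L^2(C)}\lesssim m(g)$ and $\int_Sd_0^{-1}d_g^{-1}\lesssim m(g)$.
\item[\emph{(b)}] The groups $\langle\gamma\rangle$ equidistribute in $T$ as $q\to\infty$, and $\frac1q\sum_{j\neq0}m(\gamma^j)^{5/4}\lesssim1$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{dist}, $\int_Cd_g^{-2}=2\pi m(g)^2$. In the coordinates $\zeta=(e^{i\phi_1}\cos\sigma,e^{i\phi_2}\sin\sigma)$, the volume element of $S$ is $\frac12\sin2\sigma\,\d\sigma\,\d\phi_1\d\phi_2$ and
\[
d_g^2\geq\sin2\sigma\,|\sin(\phi_1-\alpha_1)\sin(\phi_2-\alpha_2)|.
\]
Hence $\int_Sd_0^{-1}d_g^{-1}\lesssim\prod_k\log(2/|\sin\alpha_k|)\lesssim m(g)$, which proves (a).

By admissibility, a fixed non-trivial character of $T$ is non-trivial on $\gamma$ for large $q$. This gives equidistribution. Modulo $\pi$, the angles of $\gamma^j$ for $j\neq0$ are $\frac\pi q(n_1,n_2)$, where $0<|n_k|<q/2$ and $(n_1,n_2)$ lies in the lattice $\{n_2\equiv pn_1\}$ of covolume $q$. Distinct $j$ give distinct points, and $m(\gamma^j)\lesssim q|n_1n_2|^{-1/2}$.

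Let $1\leq N_1,N_2\leq q$. Rescale the axes, preserving area, so that the box $\{|n_k|\leq N_k\}$ becomes a square. By admissibility, every non-zero vector of the rescaled lattice has length at least $q^{1/4}$. The number of non-zero lattice points in the box is therefore $\lesssim N_1N_2/q+(N_1N_2)^{1/2}q^{-1/4}$. Summing over dyadic $N_1,N_2$ gives
\[
\frac1q\sum_{j\neq0}m(\gamma^j)^{5/4}\lesssim\sum_{N_1,N_2}\Big(\big(N_1N_2/q^2\big)^{3/8}+(N_1N_2)^{-1/8}\Big)\lesssim1.\qedhere
\]
\end{proof}

\subsection{The surgered manifolds}

\begin{dfn}
To form $M(p,q)$, remove a tubular neighbourhood of each $C_j$ from $S$. Then glue in solid tori so that the curve $\{\theta=s\}$ on the torus around $C$, and its images under $\langle\gamma\rangle$, bound discs.
\end{dfn}

We need the following result of Brittenham and Wu \cite[Theorem 1.1 \& Remark 6.3]{BW}. \emph{Suppose that a two-bridge knot is not a torus knot, and is not associated with a fraction $b_2/(b_1b_2\pm1)$ for integers $b_1,b_2$. Then every non-trivial Dehn surgery on it is hyperbolic.}

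\begin{proof}[Proof of Theorem \ref{thm1}(a)]
The quotient of $S$ by the dihedral group $\langle\gamma,h_2\rangle$ is a 3-sphere. The quotient map is branched over the two-bridge knot with fraction $p/q$, and the preimage of this knot is $\bigcup_jC_j$ \cite[\S3]{Walsh}. The involution $h_2$ acts by $(s,\theta)\mapsto(s,\theta+\pi)$ near $C$. It extends freely over the new solid torus, as a half turn along its core. Hence the dihedral group acts freely on $M(p,q)$, and the quotient is a Dehn surgery on the knot. Its slope meets the meridian once, so it is non-trivial.

A torus knot has $p\equiv\pm1$, which is not admissible. Suppose the knot has fraction $b_2/(b_1b_2\pm1)$, and let $b=\min(|b_1|,|b_2|)$. By Schubert's classification, $q=|b_1b_2\pm1|$ and either $p\equiv\pm b$ or $pb\equiv\pm1$ modulo $q$. Since $0<b\leq\sqrt{q+1}$, this is not admissible either. Thus $M(p,q)$ covers a closed hyperbolic manifold with degree $2q$. Volumes of hyperbolic 3-manifolds have a positive lower bound, so the volume of $M(p,q)$ tends to infinity.

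The linking matrix of the surgery is circulant with entries $\pm1$. Up to an overall sign, the linking number of $C_0$ and $C_j$ is the sign of $\sin(2\pi j/q)\sin(2\pi pj/q)$, and both signs occur by equidistribution. If $q$ is an odd prime, a polynomial $\sum_{j=0}^{q-1}\pm\,t^j$ with both signs has no root among the $q$th roots of unity. The matrix is therefore non-singular.
\end{proof}

\section{Singular Jacobi fields}\label{s3}

Away from the circles, our Lagrangians will be close to graphs of Jacobi fields with poles. In this section we construct these fields.

\subsection{One circle}

\begin{dfn}
Let $\cY^k$ be the space of odd, $\pi$-periodic, real functions of $s$ of Sobolev class $H^k$. Integrals in $s$ are over $[0,2\pi]$ unless stated otherwise. For $y\in\cY^2$, define functions of $u\neq0$ by
\[
E[y]=\frac{|u|^3}{u}\big(\tfrac13y'+iy\big)\qquad\text{and}\qquad a[y]=\tfrac13|u|(y''+9y).
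\]
We also regard them as functions of $s$ by setting $|u|=1$. Let $v[y]$ be the even solution of
\[
(\curl-3)v[y]=2\pi y\,\d s\;\delta_C,
\]
where $\delta_C$ is length measure on $C$, and let $W[y]$, $X[y]$ be its components. By uniqueness, $v[y]$ is $\Gamma_0$-invariant.
\end{dfn}

If $F=|u|^3y(s)$ and $\Delta_u=4\partial_u\partial_{\bar u}$, then $E=\frac{2i}3F_u$ and $a=\frac13\Delta_uF$. Hence
\begin{equation}\label{Ea}
2iE_{\bar u}=-a .
\end{equation}

\begin{lemma}\label{pole}
\begin{itemize}
\item[\emph{(a)}] For each $k$, $|\nabla^kv[y]|\lesssim\|y\|_{C^1}\,d_0^{-1-k}$.
\item[\emph{(b)}] Let $y$ be smooth. For $|u|=1$ and $0<|z|\leq\frac12$,
\[
zW[y]=E[y]+O\big(|z|^2\log|z|\big),\quad X[y]=a[y]\log|z|+Ra[y]+O\big(|z|^2\log|z|\big).
\]
Here $R$ is a fixed Fourier multiplier whose symbol is real, even and $O(\log(2+|n|))$ at frequency $n$. The remainders obey the same bounds after any fixed number of applications of $\partial_s$, $z\partial_z$ and $\bar z\partial_{\bar z}$, with constants $\lesssim\|y\|_{C^N}$.
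\end{itemize}
\end{lemma}

\begin{proof}
The source and its codifferential are measures on $C$ with densities $\lesssim\|y\|_{C^1}$. The $j$th derivatives of the kernel of $(\Delta-9)^{-1}$ on $S/\{\pm1\}$ are $O(\mathrm{dist}^{-1-j})$. Part (a) follows from \eqref{green} by integrating along $C$.

For (b), write $r=|z|$. Given a real function $f(u,r)$, homogeneous of degree three, set
\begin{equation}\label{potential}
zW=\tfrac{2i}3f_u,\qquad X=-\frac{f_r}{3r}.
\end{equation}
The right-hand side of \eqref{jacobi} is then $-\frac13(\Delta_uf+f_{rr}-f_r/r)\,\omega_u\w\d\log r$. We can recursively choose constants $c_k,c_k'$ so that this vanishes formally for
\[
f=F-\tfrac12r^2\log r\,\Delta_uF+\sum_{k\geq2}(c_k\log r+c_k')\,r^{2k}\Delta_u^kF .
\]
Truncate the series at a high order, and cut off the resulting field away from $C$. We obtain a $\Gamma_0$-invariant form $v_0$. By \eqref{oneform},
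\[
v_0=y\,\d\theta-\tfrac13y'\,\d\log r+O(\log r).
\]
By Stokes' Theorem, $(\curl-3)v_0$ equals $2\pi y\,\d s\,\delta_C$ plus a form with as many bounded derivatives as we wish. By \eqref{green}, $v[y]-v_0$ also has as many derivatives as we wish, bounded in terms of $\|y\|_{C^N}$. It is invariant under $h_2$, so its $w$-component is odd in $z$ and its $x$-component is even in $z$. This gives the expansions, with some function of $s$ in place of $Ra$.

It remains to identify that function. The components of a closed self-dual 2-form on $P$ are harmonic. So $X=X[y]$ is an even function on $S$ with $(3-\Delta)X=2\pi a\,\delta_C$. The Green's function of $3-\Delta$ on $S/\{\pm1\}$ is $-\cos2d/(4\pi\sin d)$, where $d$ is the distance. Letting the point tend to $e^{is}\in C$, we find that $X-a\log r$ tends to
\[
c\,a(s)-\frac12\int_0^\pi\big(a(s+\sigma)-a(s)\big)\frac{\cos2\sigma}{\sin\sigma}\,\d\sigma
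\]
for a constant $c$. At an even frequency $n$, this operator has symbol
\[
c+\frac12\int_0^\pi(1-\cos n\sigma)\frac{\cos2\sigma}{\sin\sigma}\,\d\sigma=O(\log(2+|n|)).\qedhere
\]
\end{proof}

\subsection{Many circles}

\begin{dfn}
Let $Iy$ be the $x$-component along $C$ of $\sum_{j\neq0}\gamma^j_*v[y]$. By \eqref{oneform}, $Iy=-\sum_{j\neq0}(\gamma^j_*v[y])(\partial_s)$.
\end{dfn}

By Lemma \ref{pole}(a) and $\Gamma_0$-invariance, $I$ maps $\cY^2$ to each $\cY^k$, with norm at most a power of $q$ depending on $k$. The key observation is that $I/q$ has a local limit.

\begin{prop}\label{average}
As $q\to\infty$, the operators $I/q:\cY^2\to\cY^0$ converge in norm to
\[
I_\infty y=\frac{4y}{3\pi|\sin2s|}.
\]
\end{prop}

\begin{proof}
For $g\in T$ with $m(g)<\infty$, let $I_gy=-(g_*v[y])(\partial_s)$ along $C$. By Lemmas \ref{pole}(a) and \ref{lattice}(a), $I_g:\cY^2\to L^2(C)$ is norm continuous in $g$ and has norm $\lesssim m(g)$. Lemma \ref{lattice}(b) gives equidistribution and uniform integrability. Therefore $I/q$ converges in norm to $\int_TI_g\,\d g$.

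Let $\bar v=\int_Tg_*v[y]\,\d g$. Then $(\curl-3)\bar v=\bar J$, where $\bar J$ is the $T$-average of $2\pi y\,\d s\,\delta_C$. Use the coordinate $\sigma\in(0,\frac\pi2)$ from the proof of Lemma \ref{lattice}. The circle $C$ crosses the orbit with parameter $\sigma$ orthogonally, four times. Since $y$ is odd and $\pi$-periodic, $y\,\d s=y(\sigma)\d\sigma$ at each crossing. The orbit has area $2\pi^2\sin2\sigma$, so
\[
\bar J=\frac{4y(\sigma)}{\pi\sin2\sigma}\,\d\sigma .
\]
This form is exact, so $\bar v=-\frac13\bar J$. Evaluating on $-\partial_s$ gives the result.
\end{proof}

We shall also need an auxiliary field, to account for a one-dimensional obstruction.

\begin{lemma}\label{xi}
There is a smooth $\Gamma$-invariant 1-form $\xi$ on $S$, equal to $\sin2s\,\d s$ along $C$, such that $\mu=D\xi$ vanishes within distance $q^{-2}$ of $\bigcup_jC_j$ and $|\mu|\lesssim1$. Each derivative of $\xi$ is bounded by a power of $q$.
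\end{lemma}

\begin{proof}
In \eqref{potential}, take $f=\sum_{k\geq1}c_kr^{2k}\Delta_u^{k-1}(|u|\sin2s)$, where now $c_1=\frac32$ and $c_{k+1}=-c_k/4k(k+1)$. By the Cauchy estimates, the series converges for small $r/|u|$. It gives a smooth $\Gamma_0$-invariant Jacobi field near $C$, equal to $\sin2s\,\d s$ along $C$. The $\Gamma$-invariant form $\d|\zeta_2|^2$ has the same values along $C$. Interpolate between the two at distances from $q^{-2}$ to $2q^{-2}$ from $C$, and do the same around each $C_j$. The first derivatives stay bounded because the two forms agree along the circle.
\end{proof}

\section{The matching equation}\label{s4}

We now determine the shape of the neck. Its size will be
\[
\eps=e^{-\ell q}
\]
for a parameter $\ell>0$. Define
\[
\cL_\ell y=\ell\,a[y]-I_\infty y,\qquad\cB_\ell(y,\tau)=\Big(\cL_\ell y+\tau\sin2s,\ \int y\sin2s\,\d s\Big).
\]
By Hardy's inequality, $I_\infty:\cY^1\to\cY^0$ is bounded. So $\cL_\ell$ is self-adjoint on $\cY^0$, with domain $\cY^2$ and compact resolvent.

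\begin{lemma}\label{limit}
There is an interval $[\ell_-,\ell_+]\subseteq(0,\infty)$ on which $\cB_\ell:\cY^2\oplus\R\to\cY^0\oplus\R$ is invertible, and on which $(y_\ell,\tau_\ell)=\cB_\ell^{-1}(0,1)$ has the following properties: $E[y_\ell]$ is nowhere zero with winding number one, and $\tau_{\ell_-}>0>\tau_{\ell_+}$.
\end{lemma}

\begin{proof}
The equation $\cL_\ell y=0$ is the Dirichlet problem
\[
-y''+\frac{4}{\pi\ell\sin2s}\,y=9y\qquad\text{on }(0,\tfrac\pi2).
\]
The lowest eigenvalue of the operator on the left is continuous in $\ell$. It tends to $\infty$ as $\ell\to0$ and to $4$ as $\ell\to\infty$, so it equals $9$ for some $\ell_0$. The kernel of $\cL_{\ell_0}$ is then spanned by a function $y_0$ which is positive on $(0,\frac\pi2)$. We normalise it by $\int y_0\sin2s\,\d s=1$. It follows that $\cB_\ell$ is invertible at and near $\ell_0$, and that $(y_{\ell_0},\tau_{\ell_0})=(y_0,0)$.

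Near $s=0$ we have $|y_0''(s)|\lesssim\sup_{[0,s]}|y_0'|$, so $y_0'(0)\neq0$ by Gronwall's inequality. Similarly $y_0'(\frac\pi2)\neq0$. Hence $\frac13y_0'+iy_0$ never vanishes, and it makes half a positive turn on each quarter of $C$. Thus $E[y_0]$ has winding number $2-1=1$, and this persists for $\ell$ near $\ell_0$.

Finally, pairing the equation for $y_\ell$ with $y_0$ gives $\tau_\ell=(\ell_0-\ell)\int a[y_0]\,y_\ell\,\d s$. The integral is positive near $\ell_0$ because $\ell_0a[y_0]=I_\infty y_0$.
\end{proof}

\begin{prop}\label{match}
Fix $k$. For large $q$ there are smooth functions $y\in\cY^k$ and numbers $\tau$, depending continuously on $\ell\in[\ell_-,\ell_+]$, such that the following hold with $E=E[y]$ and $a=a[y]$.
\begin{itemize}
\item[\emph{(a)}] $\|y\|_{H^2}+|\tau|\lesssim1$ and $\|y\|_{H^k}\leq q^N$.
\item[\emph{(b)}] $1\lesssim|E|\lesssim1$ on $C$, and $E$ has winding number one.
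\item[\emph{(c)}] $\tau\gtrsim1$ at $\ell_-$ and $-\tau\gtrsim1$ at $\ell_+$.
\item[\emph{(d)}] $\big\|\,a\log|\eps E|+2Ra+Iy-q\tau\sin2s\,\big\|_{H^k}\leq\eps$.
\end{itemize}
\end{prop}

\begin{proof}
Since $R$ is unbounded, we first replace it by its truncation $R_\nu$ to frequencies at most $e^{\nu q}$, where $\nu>0$ is a small constant. For large $q$, the norm of $R_\nu/q$ on $H^n$ is $O(\nu)$, independently of $n$. The equation
\begin{equation}\label{trunc}
a\,(\ell q-\log|E|)=2R_\nu a+Iy-q\tau\sin2s,
\end{equation}
together with $\int y\sin2s\,\d s=1$, can be written as
\[
(y,\tau)=(y_\ell,\tau_\ell)+\cB_\ell^{-1}\big(\mathcal N(y),0\big),\qquad
\mathcal N(y)=\frac{a\log|E|+2R_\nu a}{q}+\Big(\frac Iq-I_\infty\Big)y .
\]
Choose a radius so that the estimates in (b) and (c) hold throughout the ball of that radius about $(y_\ell,\tau_\ell)$ in $\cY^2\oplus\R$. This is possible since $H^2\subseteq C^1$. On this ball, the size and the Lipschitz constant of $\mathcal N:\cY^2\to\cY^0$ are $O(\nu)+o(1)$ by Proposition \ref{average}. Fix $\nu$ small. The Contraction Mapping Theorem gives a solution of \eqref{trunc} in the ball, continuous in $\ell$.

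The right-hand side of \eqref{trunc} is smooth, so $y$ is smooth by bootstrapping. Since $y$ has only even frequencies, $\|y\|_{H^{n+2}}$ is comparable with $\|a\|_{H^n}$. By (b), there is a fixed smooth function $G$ on $\R^2$ with $\log|E|=(\partial_2G)(y,y')$. Then
\[
y''\log|E|=\big(G(y,y')\big)'-y'(\partial_1G)(y,y').
\]
As $\|y\|_{C^1}\lesssim1$, Moser's estimate for compositions gives $\|a\log|E|\|_{H^n}\leq c_n(1+\|a\|_{H^n})$. Hence \eqref{trunc} yields
\[
\ell\,\|a\|_{H^n}\leq\big(O(\nu)+c_n/q\big)\|a\|_{H^n}+q^{N_n}.
\]
The $O(\nu)$ term does not depend on $n$, so we may assume that it is less than $\ell/2$. For each fixed $n$ and large $q$, we deduce that $\|a\|_{H^n}$ is bounded by a power of $q$. This proves (a), and continuity in $H^k$ follows by interpolation. Finally,
\[
\|(R-R_\nu)a\|_{H^k}\lesssim e^{-(n-k-1)\nu q}\|a\|_{H^n},
\]
and (d) follows on choosing $n$ with $(n-k-1)\nu>\ell_+$.
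\end{proof}

\section{Approximately Lagrangian immersions}\label{s5}

We fix $k$ large enough for all the derivative bounds below, and take $y,\tau,E,a$ from Proposition \ref{match}.

\begin{note}
Near $C$, we write $f=O_*(g)$ if $f$ and its derivatives up to order ten are bounded by $q^Ng$. Derivatives are taken with respect to $s$ and the real and imaginary parts of $\log z$ or $\log w$. We only use this notation where $|z|,|w|\geq\eps$, so it absorbs logarithms. For a form, it refers to the coefficients in a coframe of length comparable with one.
\end{note}

Let $W,X$ be the components of the field $\sum_j\gamma^j_*v[y]+q\tau\xi$ on $S$. On $S'$, take the normal field whose $z$- and $x$-components are
\begin{equation}\label{otherfield}
Z(u,w)=W[y](u,w),\qquad X'(u,w)=-X[y](u,w).
\end{equation}
This is the image of $v[-y]$ under $(u,z,w)\mapsto(u,-w,z)$, so it is a $\Gamma_0$-invariant Jacobi field on $S'\setminus C$.

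The field $\sum_{j\neq0}\gamma^j_*v[y]+q\tau\xi$ is smooth near $C$ and invariant under $h_2$. Its derivatives there are bounded by powers of $q$. Lemma \ref{pole} therefore gives, for $|u|=1$ and $\eps\leq|z|,|w|\leq q^{-3}$,
\begin{equation}\label{expand}
\begin{aligned}
zW&=E+A,&X&=a\log|z|+b+B,\\
wZ&=E+A',\qquad&X'&=-a\log|w|+b'+B'.
\end{aligned}
\end{equation}
Here $A,B=O_*(|z|^2)$ are functions of $(u,z)$, $A',B'=O_*(|w|^2)$ are functions of $(u,w)$, and
\[
b=Ra+Iy-q\tau\sin2s,\qquad b'=-Ra .
\]
Proposition \ref{match}(d) says that
\begin{equation}\label{matched}
a\log|\eps E|+b-b'=O_*(\eps).
\end{equation}

\begin{dfn}
Let $r_1=\eps^{1/10}$. Let $\kappa$ be a cut-off function at scale $r_1$, equal to $1$ on $[0,r_1/4]$ and to $0$ on $[r_1/2,\infty)$. Let $\chi(t)$ be a fixed cut-off function, equal to $0$ for $t\leq-\frac12$ and to $1$ for $t\geq0$. For $|u|=1$, write $z=\sqrt\eps\,e^{t+i\theta}$. The \emph{neck} is the radial projection to $\cS^6$ of the set where $|u|=1$, $\eps\leq|z|,|w|\leq r_1$ and
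\begin{equation}\label{neck}
\begin{aligned}
zw&=\eps\big(E+\kappa(|w|)A+\kappa(|z|)A'\big),\\
x&=\eps\big(\chi(t)X+(1-\chi(t))X'\big).
\end{aligned}
\end{equation}
\end{dfn}

Put $r=\sqrt\eps\,e^{|t|}$. The Implicit Function Theorem solves the first equation for $w$, giving
\begin{equation}\label{zw}
zw=\eps E\big(1+O_*(r^2)\big).
\end{equation}
Thus $(s,t,\theta)$ are coordinates on the neck, and $r$ is comparable with $\max(|z|,|w|)$. The induced metric is uniformly equivalent to
\begin{equation}\label{metric}
\d s^2+r^2(\d t^2+\d\theta^2).
\end{equation}

Where $|z|\geq r_1/2$, equations \eqref{neck} describe the graph of $\eps(W,X)$. Where $|w|\geq r_1/2$, they describe the graph of $\eps(Z,X')$. We may therefore join the radial projections of these graphs over $S$ and $S'$ by the neck, and use $\gamma^j$ to do the same at each $C_j$. The result is a $\Gamma$-equivariant immersion
\[
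\iota:M\longrightarrow\cS^6
\]
of a closed 3-manifold. We give $M$ the induced metric, and the orientation which agrees with those of $S$, $S'$ and $\d s\w\d t\w\d\theta$.

The curves $\arg w=\text{const}$ on the torus $\{t=0\}$ bound discs on the side of $S'$. By \eqref{zw} and Proposition \ref{match}(b), they are isotopic to $\{\theta=s\}$. Hence $M\cong M(p,q)$. Outside the necks the graphs have slope at most $q^N\eps r_1^{-2}$, so $M$ has volume $2\pi^2(q+1)+o(1)$.

We transfer forms from the spheres to $M$ by the nearest point projections. We use the projection to $S$ where $t\geq-2$ and the projection to $S'$ where $t\leq2$, including the adjoining graphs. These maps are uniformly locally bi-Lipschitz. They distort the metric by a factor $1+o(1)$ outside the parts $\{|t|\leq\sqrt q\}$ of the necks. In particular, $\mu=D\xi$ becomes a bounded 2-form on $M$, supported away from the necks.

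\begin{dfn}
Let $\delta=\eps^{5/9}$. For forms on $M$, put $\|f\|_j=\sum_{i\leq j}\delta^i\|\nabla^if\|_{L^2}$. For a 2-form $e$, put $\|e\|_{\mathcal E}=\|e\|_3+\|\d e\|_3$.
\end{dfn}

Since $q^N\delta/\sqrt\eps\to0$, the immersion $\iota$ has uniformly bounded geometry, to the order we need, after lengths are multiplied by $\delta^{-1}$.

\begin{prop}\label{error}
We have $\iota^*\omega=\eps q\tau\mu+e_0$, where $\|e_0\|_{\mathcal E}\leq q^N\eps^2$. Moreover, $\delta^j|\nabla^j\iota^*\omega|+\delta^j|\nabla^j\iota^*\Upsilon|\leq q^N\eps$ for $j\leq5$.
\end{prop}

\begin{proof}
First consider the cone over the part of the neck where $|z|,|w|\leq r_1/4$. Extend $A,B,A',B'$ homogeneously, so that \eqref{expand} holds with $b,b'$ functions of $u$. By \eqref{jacobi}, the Jacobi equations on the two spheres read
\begin{align}
\d X\w(\omega_u+\omega_z)+\Re\big(\d u\w\d\log z\w\d(E+A)\big)&=0,\label{id1}\\
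\d X'\w(\omega_u+\omega_w)-\Re\big(\d u\w\d\log w\w\d(E+A')\big)&=0.\notag
\end{align}
By \eqref{Ea}, $\Re(\d u\w\d\log w\w\d E)=-a\,\d\log|w|\w\omega_u$. The second equation therefore reduces to
\begin{equation}\label{id2}
\d X'\w\omega_w+\d B'\w\omega_u-\Re(\d u\w\d\log w\w\d A')=0 .
\end{equation}
On the cone, $\d z\w\d w=\eps\,\d\log z\w\d(E+A+A')$. Substituting this in \eqref{phi} and subtracting \eqref{id1} and \eqref{id2}, we obtain
\begin{align*}
\eps^{-1}\varphi_0={}&\d(x/\eps-X)\w(\omega_u+\omega_z)+\d(x/\eps-X')\w\omega_w\\
&-\d B'\w\omega_u+\Re\big(\d u\w\d\log(zw)\w\d A'\big).
\end{align*}
By \eqref{matched} and \eqref{zw},
\[
X-X'=a\log|zw|+b-b'+B-B'=O_*(r^2).
\]

Suppose that $t\geq-1$, so that $|z|$ is comparable with $r$ and $|w|$ with $\eps/r$. We claim that each of the four terms is $O_*(\eps^2r^{-3})$. The first is $O_*(r)$, and it is supported where $r$ is comparable with $\sqrt\eps$. For the second, we use $\d(x/\eps-X')=O_*(r)$ and $\d w=O_*(\eps r^{-2})$. For the last two, we use $\d A',\d B'=O_*(\eps^2r^{-3})$ and $\d\log(zw)=O_*(1)$. The case $t\leq-1$ is the same with the roles of the spheres exchanged. Hence $\iota^*\omega$ and $\d\iota^*\omega=3\iota^*\Upsilon$ are $O_*(\eps^3r^{-3})$ on this region. By \eqref{metric}, their $L^2$ norms there are at most $q^N\eps^2$.

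On the rest of $M$ we use \eqref{graph}. There the $j$th derivatives of $W,X,Z,X'$ are at most $q^Nr_1^{-1-j}$, so the cubic term is at most $q^N\eps^3r_1^{-6}$. At the ends of the necks, $\iota$ differs from the graphs by $O_*(\eps^3r_1^{-3})$. The radial projection multiplies the 2-form by a factor $1+O(q^N\eps^2r_1^{-2})$. Each derivative costs at most $q^Nr_1^{-1}$. Thus $e_0$, $\d e_0$ and their $\delta$-scaled derivatives are bounded by $q^N\eps^3r_1^{-7}\leq\eps^2$. Both claims follow.
\end{proof}

\section{The linear estimate}\label{s6}

Let $D=\d-3*$ on $M$. We show that $D$ is uniformly invertible on $\Gamma$-invariant forms, apart from one direction. The tool is the \emph{helicity} $\int v\w\d v$, which does not depend on the metric and so behaves well across the necks. In this section $\|\cdot\|$ is the $L^2$ norm.

\begin{dfn}
For a $\Gamma$-invariant 1-form $v$ on $M$, let $Y(s,t)$ be the mean of $v(\partial_\theta)$ over $\theta$ in the neck. Let $\eta(s)$ be the mean of $qY$ over $|t|\leq\ell q/4$, and put $\lambda(v)=\int\eta\sin2s\,\d s$. By invariance under $h_1$ and $h_3$, the function $\eta$ is $\pi$-periodic and odd.
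\end{dfn}

\begin{prop}\label{linear}
For large $q$, every smooth $\Gamma$-invariant 1-form $v$ and every $\hat\tau\in\R$ satisfy
\[
\|v\|+|\hat\tau|\lesssim\|Dv-\hat\tau\mu\|+|\lambda(v)| .
\]
\end{prop}

Suppose that this fails. Then there is a sequence with $q\to\infty$, $\ell\to\ell_\infty$ and $\hat\tau\to\hat\tau_\infty$ along which
\begin{equation}\label{contra}
\|v\|+|\hat\tau|=1,\qquad\|Dv-\hat\tau\mu\|\to0,\qquad\lambda(v)\to0 .
\end{equation}
We derive a contradiction in three lemmas.

We have $\|\d v\|\lesssim1$, and there are $q$ congruent necks. So \eqref{metric} gives
\begin{equation}\label{Ybound}
q\iint_{|t|\leq\ell q/4}\big(Y^2+Y_s^2+r^{-2}Y_t^2\big)\,\d s\,\d t\lesssim1 .
\end{equation}
Hence $\eta$ is bounded in $\cY^1$, and we may assume that it converges uniformly to some $\eta_\infty\in\cY^1$. Since $r\leq\eps^{1/4}$ in this region, \eqref{Ybound} also gives
\begin{equation}\label{Yconst}
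\sup_{|t|\leq\ell q/4}\|qY(\cdot,t)-\eta\|_{L^2(\d s)}\lesssim q^{1/2}\eps^{1/4}.
\end{equation}
Let $Y_0(s)$ be the mean of $Y$ over $|t|\leq1$. Then $\|qY_0\|_{H^1}\lesssim q^{1/2}$ by \eqref{Ybound}. Interpolating with \eqref{Yconst} shows that $qY_0\to\eta_\infty$ uniformly.

We shall also use the function $\Theta=\frac1q\sum_j(d_j+\sqrt\eps)^{-1}$ on $S$. By Lemma \ref{lattice},
\begin{equation}\label{Theta}
\|\Theta\|^2\lesssim\frac1q\Big(|\log\eps|+\sum_{j\neq0}m(\gamma^j)\Big)\lesssim1 .
\end{equation}

\begin{lemma}\label{periods}
We have $\eta_\infty=0$ and $\hat\tau_\infty=0$. Consequently $\int_Mv\w\d v\to3$.
\end{lemma}

\begin{proof}
Fix a smooth $\psi\in\cY^2$. Let $U=\sum_j\gamma^j_*v[\psi]$ on $S$. Let $U'$ be the 1-form on $S'$ given by \eqref{otherfield} with $\psi$ in place of $y$. Define a $\Gamma$-invariant test form on $M$ by
\[
\Psi=q^{-1}\big(\chi U+(1-\chi)U'\big).
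\]
As $U$ and $U'$ are Jacobi fields, $D\Psi$ is the sum of $q^{-1}\d\chi\w(U-U')$ in each neck and terms due to the difference between the Hodge stars of $M$ and of the spheres.

The latter terms tend to zero in $L^2$. Indeed, $|U|/q\lesssim\Theta$ and $|U'|/q\lesssim(q|w|)^{-1}$, so by \eqref{Theta} both parts of $\Psi$ are bounded in $L^2(M)$. The Hodge stars differ by $o(1)$ outside the regions $\{|t|\leq\sqrt q\}$. These regions together contribute only $O(q^{-1/2})$ to the squared norms.

For $|t|\leq1$, \eqref{oneform} and Lemma \ref{pole} give
\begin{align*}
U&=-\Re\big(uE[\psi]\,\d\log z\big)-\big(a[\psi]\log|z|+I\psi+O(1)\big)\d s+O_*(\sqrt\eps),\\
U'&=\Re\big(uE[\psi]\,\d\log w\big)+\big(a[\psi]\log|w|+O(1)\big)\d s+O_*(\sqrt\eps),
\end{align*}
where the $O(1)$ terms depend only on $s$. Now $\log|E|$ is bounded, and $\partial_s\log E$ is bounded in $L^2(\d s)$. By \eqref{zw} and Proposition \ref{average},
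\[
q^{-1}(U-U')=g(s)\,\d s+O_*(\sqrt\eps),\qquad\text{where }g\to\cL_{\ell_\infty}\psi\text{ in }L^2(\d s).
\]
The remainder contributes at most $q^N$ to $|D\Psi|$, on a set of volume $O(q\eps)$. Summing over the necks and using \eqref{Yconst}, we find that
\[
\int_Mv\w D\Psi=-2\pi\iint qY\chi'g\,\d s\,\d t+o(1)\longrightarrow-2\pi\int\eta_\infty\,\cL_{\ell_\infty}\psi\,\d s .
\]
On the other hand, $D$ is formally self-adjoint, so the same integral equals
\[
\int_MDv\w\Psi=\frac{\hat\tau}q\int_SD\xi\w U+o(1)=2\pi\hat\tau\int\psi\sin2s\,\d s+o(1).
\]
The last step uses the distributional equation for $v[\psi]$ and Lemma \ref{xi}.

Hence $\cL_{\ell_\infty}\eta_\infty+\hat\tau_\infty\sin2s=0$ weakly, and so $\eta_\infty\in\cY^2$. As $\lambda(v)\to0$, we have $\cB_{\ell_\infty}(\eta_\infty,\hat\tau_\infty)=0$. Both limits vanish by Lemma \ref{limit}. Then \eqref{contra} gives $\|v\|\to1$ and $\|\d v-3*v\|\to0$, which proves the last claim.
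\end{proof}

We next move $v$ to the spheres, after making it independent of $\theta$ in the middle of each neck. On $\{|t|\leq2\}$, let $v^\circ$ be $v$ minus its $\theta$-average. On forms of zero $\theta$-average, let $\mathsf h$ be contraction with $\partial_\theta$ followed by the inverse of the Lie derivative along $\partial_\theta$. Then $\d\mathsf h+\mathsf h\d=1$, and $\mathsf h$ has $L^2$ operator norm $\lesssim\sqrt\eps$. Let $\chi_1(t)$ be a cut-off function supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. In every neck, replace $v$ by
\[
v_1=v-\d(\chi_1\mathsf hv^\circ)-\chi_1\mathsf h\,\d v^\circ .
\]
Since $|\d\chi_1|\lesssim\eps^{-1/2}$, we have $\|v_1\|+\|\d v_1\|\lesssim1$. Also, $v-v_1$ is exact up to an error of norm $O(\sqrt\eps)$, so the helicity changes by $o(1)$. The form $v_1$ is $\Gamma$-invariant, and for $|t|\leq1$,
\[
v_1=\beta+Y\d\theta=\beta'-Y\d\theta',\qquad\theta'=\arg E-\theta,\quad\beta'=\beta+Y\d\arg E,
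\]
where $\beta$ and $\beta'$ are 1-forms in the variables $(s,t)$.

Cut every neck at $t=-1$ and identify the central component with $S\setminus\bigcup_jC_j$. For this we use the projection where $t\geq0$, and $z/|u|=\sqrt\eps\,(1+t)e^{i\theta}$ where $-1<t\leq0$. Define $\tilde v$ on $S$ to be $v_1$ where $t\geq0$, and
\[
\tilde v=\beta+\chi(t)Y\d\theta\qquad\text{where }-1<t\leq0 .
\]
Similarly, cut the neck around $C$ at $t=1$ and identify the outer component with $S'\setminus C$. Here we use $w/|u|=\sqrt\eps\,Ee^{-t-i\theta}$ for $-1\leq t\leq0$, and the same formula with $1-t$ in place of $e^{-t}$ for $0\leq t<1$. For $t\leq-2$ we use the projection. By \eqref{zw}, the two maps agree up to a factor $1+O_*(\eps)$ on $[-2,-1]$, and we interpolate between them there. Define $\tilde v'$ on $S'$ to be $v_1$ where $t\leq0$, and
\[
\tilde v'=\beta'-\chi(-t)Y\d\theta'\qquad\text{where }0\leq t<1 .
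\]
The forms $\tilde v$ and $\tilde v'$ are even. Each is bounded and has bounded exterior derivative, so the circles contribute nothing to their distributional derivatives.

\begin{lemma}\label{split}
$\displaystyle\int_Mv\w\d v=\int_S\tilde v\w\d\tilde v+q\int_{S'}\tilde v'\w\d\tilde v'+o(1)$.
\end{lemma}

\begin{proof}
The two integrals on the right add up to the helicity of $v_1$, plus the integrals over the regions $\{-1<t<0\}$ in $S$ and $q$ times the integral over $\{0<t<1\}$ in $S'$. For a function $f(s,t)$,
\[
(\beta+f\d\theta)\w\d(\beta+f\d\theta)=\big(2f\,\d\beta-\d(f\beta)\big)\w\d\theta .
\]
The same formula holds for $\beta'-f\d\theta'$, with $\beta'$ in place of $\beta$ on the right. We apply it with $f=\chi(\pm t)Y$.

The coefficients of $\d s\w\d t$ in $\d\beta$ and $\d\beta'$ have $L^2(\d s\,\d t)$ norm $\lesssim q^{-1/2}$, by the bound on $\d v_1$ and \eqref{Ybound}. By \eqref{Yconst}, $Y$ has norm $\lesssim q^{-1}$ on $\{|t|\leq1\}$. So the terms $2f\,\d\beta$ and $2f\,\d\beta'$ contribute $O(q^{-1/2})$ in total.

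The exact terms give boundary integrals at $t=0$ with opposite signs. Their total is $\pm2\pi q\int Y(s,0)^2\,\d\arg E$. This is $O(q^{-1})$ by \eqref{Yconst}, because $\partial_s\arg E$ is bounded in $L^2$ and is pointwise at most $q^N$.
\end{proof}

\begin{lemma}\label{vanish}
Both $\int_S\tilde v\w\d\tilde v$ and $q\int_{S'}\tilde v'\w\d\tilde v'$ tend to zero.
\end{lemma}

\begin{proof}
Let $\varpi=\sup|qY_0|$, which tends to zero by Lemma \ref{periods}. On $S$, write
\[
\curl\tilde v=\Xi+J,\qquad J=\sum_jJ_j,\qquad J_j=\gamma^j_**(Y_0\,\d\chi\w\d\theta).
\]
The forms $\tilde v$ and $\Xi$ are bounded in $L^2$. The only term needing comment is $(Y-Y_0)\d\chi\w\d\theta$, which is controlled by the term $r^{-2}Y_t^2$ in \eqref{Ybound}. The form $J_j$ is supported within $O(\sqrt\eps)$ of $C_j$ and satisfies $|J_j|\lesssim\varpi/(q\eps)$. In particular $\|J\|_{L^1}\lesssim\varpi$.

Outside the regions $\{|t|\leq\sqrt q\}$ we have $\Xi-3\tilde v\to0$ in $L^2$, and the volume of those regions tends to zero. Hence $\Xi-3\tilde v\to0$ in $L^1(S)$. Any weak limit of $\tilde v$ is therefore an even Jacobi field on $S$, and so vanishes by \eqref{green}. It follows that $\Xi\to0$ weakly in $L^2$.

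Let $\cK=\curl\Delta^{-1}$ on 1-forms on $S$. This operator is compact and self-adjoint on $L^2$, and its kernel is $O(\mathrm{dist}^{-2})$. The Hodge decomposition gives
\[
\int_S\tilde v\w\d\tilde v=\langle\cK\Xi,\Xi\rangle+2\langle\cK J,\Xi\rangle+\sum_{i,j}\langle\cK J_i,J_j\rangle .
\]
The first term tends to zero by compactness. Integrating the kernel gives $|\cK J_j|\lesssim\varpi q^{-1}(d_j+\sqrt\eps)^{-1}$. So the second term is $O(\varpi)$ by \eqref{Theta}. For $i\neq j$, Lemma \ref{lattice}(a) gives $|\langle\cK J_i,J_j\rangle|\lesssim\varpi^2q^{-2}m(\gamma^{i-j})$, and these terms sum to $O(\varpi^2)$ by Lemma \ref{lattice}(b). Finally, the reflection $z\mapsto\bar z$ of $S$ preserves $J_0$. It reverses orientation, so it anticommutes with $\cK$. Hence $\langle\cK J_j,J_j\rangle=0$ for all $j$.

On $S'$, write $\curl(\sqrt q\,\tilde v')=\Xi'+J'$ with $J'=-\sqrt q*\big(Y_0\,\d(\chi(-t))\w\d\theta'\big)$. Since $M$ contains $q$ congruent copies of the outer component, $\sqrt q\,\tilde v'$ and $\Xi'$ are bounded in $L^2$. They tend weakly to zero exactly as before. Moreover,
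\[
|\cK J'|\lesssim\varpi q^{-1/2}(|w|+\sqrt\eps)^{-1},\qquad\text{so}\qquad\|\cK J'\|^2\lesssim\varpi^2q^{-1}|\log\eps|\to0 .
\]
The reflection $w\mapsto\bar w$ preserves $s$ and $t$ and reverses $\theta'$, so $\langle\cK J',J'\rangle=0$. The result follows.
\end{proof}

Lemmas \ref{periods}, \ref{split} and \ref{vanish} are contradictory. This proves Proposition \ref{linear}.

\section{The hyperbolic Lagrangian family}\label{s7}

Let $\mathcal A$ be the space of $\Gamma$-invariant 1-forms on $M$ with norm $\|\cdot\|_4$. Let $\mathcal E$ be the space of $\Gamma$-invariant 2-forms for which $\|\cdot\|_{\mathcal E}$ is finite.

\begin{lemma}\label{inverse}
The map $(v,\hat\tau)\mapsto(Dv-\hat\tau\mu,\lambda(v))$ is an isomorphism $\mathcal A\oplus\R\to\mathcal E\oplus\R$, whose inverse has norm at most $q^N$.
\end{lemma}

\begin{proof}
Split $v$ into its closed and coexact parts $v^{\rm cl}$ and $v^{\rm co}$. By Hodge theory, $v\mapsto\d v^{\rm co}-3*v^{\rm cl}$ is an isomorphism $\mathcal A\to\mathcal E$, and $v\mapsto*v^{\rm co}$ is compact. So our map is Fredholm of index zero.

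If $e=Dv-\hat\tau\mu$, then
\[
\d v=3*v+e+\hat\tau\mu\qquad\text{and}\qquad-3\,\d{*v}=\d e+\hat\tau\,\d\mu .
\]
Bounded geometry at scale $\delta$ gives the elliptic estimates $\|v\|_{j+1}\lesssim\|v\|_j+\delta\|\d v\|_j+\delta\|\d{*v}\|_j$ for $j\leq3$. We also have $\|\mu\|_{\mathcal E}\leq q^N$. Together with Proposition \ref{linear}, these give
\[
\|v\|_4+|\hat\tau|\leq q^N\big(\|e\|_{\mathcal E}+|\lambda(v)|\big).
\]
The map is thus injective, and hence an isomorphism.
\end{proof}

We now prove the main result.

\begin{proof}[Proof of Theorem \ref{thm1}(b)]
By Proposition \ref{error}, the tangent planes of $\iota$ are close to planes on which $\omega$ and $\Upsilon$ vanish. So $V\mapsto v=\iota^*(V\hook\omega)$ identifies normal fields with 1-forms, almost isometrically. Put $\iota_v=(\iota+V)/|\iota+V|$. By Cartan's formula,
\[
\iota_v^*\omega=\iota^*\omega+Dv+\mathcal Pv+Q(v),\qquad\mathcal Pv=3\big(\iota^*(V\hook\Upsilon)+*v\big),
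\]
where $Q$ vanishes to second order at $v=0$.

The bundle map $\mathcal P$ is a smooth function of the tangent plane. By \eqref{star}, it vanishes on the planes where $\omega=\Upsilon=0$, and these four equations cut out their zero set transversely. By Proposition \ref{error}, $\mathcal P$ and its $\delta$-scaled derivatives are at most $q^N\eps$. Hence
\begin{equation}\label{Pest}
\|\mathcal Pv\|_{\mathcal E}\leq q^N\eps\delta^{-1}\|v\|_4=q^N\eps^{4/9}\|v\|_4 .
\end{equation}

Since $\d\iota_v^*\omega=3\iota_v^*\Upsilon$, the form $\d Q(v)$ is three times the second order remainder of $\iota_v^*\Upsilon$. Thus $Q(v)$ and $\d Q(v)$ both involve only one derivative of $v$. They are smooth functions of $(v/\delta,\nabla v)$, vanishing to second order, with uniform bounds at scale $\delta$. At this scale the Sobolev inequalities read $\sup|f|\lesssim\delta^{-3/2}\|f\|_3$ and $\|fg\|_3\lesssim\delta^{-3/2}\|f\|_3\|g\|_3$. Therefore
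\begin{equation}\label{Qest}
\|Q(v)-Q(v')\|_{\mathcal E}\lesssim\delta^{-7/2}\big(\|v\|_4+\|v'\|_4\big)\|v-v'\|_4
\end{equation}
whenever $\|v\|_4$ and $\|v'\|_4$ are small compared with $\delta^{5/2}=\eps^{25/18}$.

Consider the equations
\begin{equation}\label{fixed}
Dv-\hat\tau\mu=-e_0-\mathcal Pv-Q(v),\qquad\lambda(v)=0,
\end{equation}
on the ball $\|v\|_4+|\hat\tau|\leq\eps^{71/36}$. We have $\delta^{-7/2}\eps^{71/36}=\eps^{1/36}$ and $\|e_0\|_{\mathcal E}\leq q^N\eps^2$, and every positive power of $\eps$ decays faster than any power of $q$. By Lemma \ref{inverse}, \eqref{Pest} and \eqref{Qest}, the Contraction Mapping Theorem gives a unique solution in the ball. By Proposition \ref{error}, it satisfies
\[
\iota_v^*\omega=(\eps q\tau+\hat\tau)\,\mu .
\]

It remains to choose $\ell$. For fixed $(p,q)$, we may identify the manifolds $M$ for different $\ell$ equivariantly, so that the data in \eqref{fixed} vary continuously. Then $\hat\tau$ is continuous in $\ell$. Since $|\hat\tau|\leq\eps^{71/36}$, Proposition \ref{match}(c) shows that $\eps q\tau+\hat\tau$ is positive at $\ell_-$ and negative at $\ell_+$. It therefore vanishes for some $\ell$, and for this value $\iota_v^*\omega=0$.

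Finally, $|v|/\delta+|\nabla v|\lesssim\delta^{-5/2}\eps^{71/36}=\eps^{7/12}$. So $\iota_v$ is an immersion of $M(p,q)$, with volume $2\pi^2(q+1)+o(1)$. It is of class $H^4\subseteq C^2$ and its cone is calibrated. It is therefore minimal, and so real analytic after reparametrisation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
A closed hyperbolic 3-manifold is not Seifert fibred and admits no non-trivial circle action. A non-zero Killing field of the induced metric would give such an action, since the isometry group is compact. This proves the first claim. By Liu and Sun \cite{LiuSun}, given a closed oriented hyperbolic 3-manifold $M$ and any closed connected oriented 3-manifold $M'$, some finite cover of $M$ maps to $M'$ with degree one. A finite cover of an immersed Lagrangian is an immersed Lagrangian, which proves the second claim.
\end{proof}

\begin{remark}
A Lagrangian in an equatorial $\cS^6\subseteq\cS^7$ is associative \cite{LotayA}. So the manifolds $M(p,q)$ are also immersed associative 3-folds in the round 7-sphere, and links of Cayley cones in $\R^8$. We do not know whether a closed hyperbolic 3-manifold can be \emph{embedded} as a Lagrangian in $\cS^6$.
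\end{remark}

\end{document}
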